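\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsfonts}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Op}{\mathrm{Op}}
\newcommand{\LR}{\mathrm{LR}}
\newcommand{\hC}{\widehat{C}}
\newcommand{\Mbar}[1]{\overline{M}_{0,#1}}
\newcommand{\Msp}{\overline{M}^{\,\mathrm{sp}}_{g,r}}
\newcommand{\newword}[1]{\textbf{\emph{#1}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imag}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

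\title[Schubert problems in every genus]{Osculating Schubert problems on real stable curves of every genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Speyer proved that the solutions of a zero-dimensional Schubert problem with respect to real osculating flags form an unbranched cover of $\Mbar{r}(\RR)$, with faces indexed by growth diagrams. We extend this theorem to every genus. A smooth real curve with real points is the quotient of an open subset of $\PP^1$ by a real Schottky group, and we pose the Schubert problem for linear series on this open set which are invariant under the group.

We first show that the solutions are real and reduced, and form an unbranched cover of the moduli space of real stable curves whose marked points and nodal branches are real. We then index the sheets by growth diagrams on bordered surfaces, and describe how they are glued across the nodal curves.
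\end{abstract}

\maketitle

\section{Introduction and Summary of Results}

Let $q$ be a real number with $0<|q|<1$. Every nonconstant meromorphic function on the elliptic curve $\CC^{\ast}/q^{\ZZ}$ has critical points. Suppose that we ask instead for meromorphic functions $\phi$ on $\CC^{\ast}$ such that $\phi(qz)$ is a M\"obius transform of $\phi(z)$. Up to automorphisms of the target, those without critical points are $z$, $z^2$, $z^3$, \dots. They are all real, and they persist at $q=0$, where the curve acquires a node. There, $z^k$ solves a Schubert problem on $\PP^1$ with matching conditions at the two branches of the node. We will show that this picture holds in every genus, for maps to any projective space, with arbitrary Schubert conditions.

Fix $d \geq 2$. Let $\phi$ be a holomorphic map from a connected Riemann surface to $\PP^{d-1}$, with image in no hyperplane. If the hyperplane sections vanish at $p$ to orders $e_1<\cdots<e_d$, the \newword{ramification} of $\phi$ at $p$ is the partition $(e_d-d+1, \ldots, e_2-1, e_1)$. We identify partitions which differ by columns of height $d$, so a partition $\mu$ amounts to an irreducible representation $V_{\mu}$ of $\SL_d$. The complementary partition $\mu^C$ corresponds to the dual representation.

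Suppose that $\sum |\lambda_i| = d(n-d)$, and intersect the Schubert varieties in $G(d,n)$ given by $\lambda_1$, \dots, $\lambda_r$ and the osculating flags at $z_1$, \dots, $z_r \in \PP^1$. The points of the intersection are the maps $\PP^1 \to \PP^{d-1}$, up to $\PGL_d$, with ramification $\lambda_i$ at $z_i$ and no other ramification. For real $z_i$ they are real and reduced, by Mukhin, Tarasov and Varchenko~\cite{MTV}, following Eremenko and Gabrielov~\cite{EG} for $d=2$. Speyer~\cite[Theorems 1.2 and 1.4]{Speyer} proved that they extend to an unbranched cover of $\Mbar{r}(\RR)$ and found the fibers over nodal curves. He then described the cover by growth diagrams~\cite[Theorems 1.5 and 1.6]{Speyer}. Our aim is to remove the restriction to genus zero from these results.

On a curve $C$ of genus $g$, the problem of finding maps with prescribed ramification has expected dimension $-(d^2-1)g$. The missing parameters have a natural source. If $C$ is real and has real points, then $C = \hC/\Gamma$, where $\Gamma \subset \PGL_2(\RR)$ is a Schottky group, free of rank $g$, and $\hC \subseteq \PP^1$ is its domain of discontinuity. Given distinct real points $z_1$, \dots, $z_r$ of $C$, we define a \newword{solution} of the Schubert problem $\lambda_{\bullet}$ to be a holomorphic map $\phi : \hC \to \PP^{d-1}$, with image in no hyperplane and taken up to $\PGL_d(\CC)$, such that
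\begin{enumerate}
\item $\phi$ is equivariant for some homomorphism $\Gamma \to \PGL_d(\CC)$, and
\item $\phi$ has ramification $\lambda_i$ at the points over $z_i$, and no other ramification.
\end{enumerate}
We write $\cS(C, \lambda_{\bullet})$ for the set of solutions. In genus zero, $\Gamma$ is trivial and this is the usual Schubert intersection. A solution is \newword{real} if it has a representative commuting with conjugation, and \newword{reduced} if it has no nontrivial first order deformation.

Now let $C$ be a real stable curve of genus $g$ with $r$ marked points. By its components $C_v$ we mean those of its normalization. Their \newword{special points} are the marked points and the preimages of nodes. We call $C$ \newword{split} if every component has real points and every special point is real. Split curves form an open suborbifold $\Msp$ of the moduli space of real stable curves; in genus zero it is all of $\Mbar{r}(\RR)$. For split $C$, put
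\begin{equation} \label{eq fiber}
\cS(C, \lambda_{\bullet}) = \bigsqcup_{\nu} \prod_v \cS(C_v, \nu).
\end{equation}
Here $\nu$ runs over all ways to attach partitions to the special points, with $\lambda_i$ at $z_i$ and complementary partitions at the two branches of each node. Let $\cS(\lambda_{\bullet})$ be the union of these sets over $\Msp$. We topologize it in Section~\ref{sec family}, using the coefficients of the differential equation satisfied by $\phi$.

\begin{theorem} \label{thm cover}
Let $2g-2+r>0$, and let $\lambda_1$, \dots, $\lambda_r$ be any partitions with at most $d$ parts. On a split curve, every solution is real and reduced. The map $\cS(\lambda_{\bullet}) \to \Msp$ is an unbranched cover. When $g=0$, it is Speyer's cover of $\Mbar{r}(\RR)$.
\end{theorem}

In particular, every solution has a limit when the curve degenerates to a split curve, and every point of~\eqref{eq fiber} deforms uniquely to each nearby real curve.

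We next describe the cover. The quotient of a smooth split curve by conjugation is a compact surface $\Sigma$, possibly nonorientable, with $r$ marked points on its boundary. A \newword{triangulation} of $\Sigma$ is an isotopy class of systems of disjoint arcs, ending on the boundary away from the marked points, which cut $\Sigma$ into discs with three sides each. Here a side is a copy of an arc or a marked point. A \newword{flip} removes an arc between two distinct triangles and inserts the other diagonal of the resulting quadrilateral.

Write $\LR(\lambda, \mu, \nu)$ for the set of solutions on the three-pointed line. Its size is the Littlewood-Richardson number $\dim (V_{\lambda} \otimes V_{\mu} \otimes V_{\nu})^{\SL_d}$, and Speyer indexes it by dual equivalence classes of skew tableaux. A \newword{labeling} of a triangulation puts $\lambda_i$ at $z_i$, complementary partitions on the two sides of each arc, and an element of $\LR(\lambda, \mu, \nu)$ in each triangle with sides $\lambda$, $\mu$, $\nu$. Following Speyer's cover along an edge of $\Mbar{4}(\RR)$ gives a bijection between the labelings of the two triangulations of a quadrilateral. We call this bijection \newword{shuffling}, after the operation on tableaux which computes it~\cite[Sections 7 and 8]{Speyer}. A \newword{growth diagram on $\Sigma$} is a choice of labeling for every triangulation, such that each flip shuffles the labels inside its quadrilateral and preserves the others.

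\begin{theorem} \label{thm growth}
Over the Teichm\"uller space of $\Sigma$, the cover $\cS(\lambda_{\bullet})$ is trivial, and its sheets are in bijection with growth diagrams on $\Sigma$. The labeling of a triangulation is the limit of the sheet as the arcs of that triangulation are contracted. Every labeling of any one triangulation extends to exactly one growth diagram.
\end{theorem}

The gluing of sheets across nodal curves is given in Proposition~\ref{prop wall}. Thus the cover in every genus is determined by Speyer's cover for four points.

\begin{cor} \label{cor count}
Let $C$ be a smooth split curve. Each triangulation of $\Sigma$ gives a bijection between $\cS(C,\lambda_{\bullet})$ and the labelings of that triangulation. If $g \geq 1$, there are infinitely many solutions when $d$ divides $\sum |\lambda_i|$, and none otherwise.
\end{cor}

Speyer's theorem has been extended to one-dimensional Schubert problems by Levinson~\cite{Lev}, and to the Gaudin model of any semisimple Lie algebra by Halacheva, Kamnitzer, Rybnikov and Weekes~\cite{HKRW}. Both works stay in genus zero. In higher genus, differential equations whose monodromy descends to $\Sigma$ occur in the conjectural analytic Langlands correspondence over $\RR$~\cite{GW, EFK}, of which the Gaudin model is a genus zero instance. For $d=2$ on smooth unmarked curves, real solutions are projective structures with real holonomy, and these are understood through grafting~\cite{Gold, Tan}. For trivial monodromy and $d=2$, the reality assertion, which is one step in our proof, is the question studied in~\cite{Shapiro}.

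The closest earlier work in higher rank is that of Dimakis and Wentworth~\cite{DW}. Extending a theorem of Faltings~\cite{Falt}, they show that $\SL_d$-opers on a fixed smooth unmarked curve meet the real local systems transversally. Lemma~\ref{lem positive} adapts their positivity identity to our setting. Transversality says nothing about existence, and two further difficulties remain. The first is to find equations which behave well at nodes; this is done in Section~\ref{sec family}. The second is that, for $g>0$, no Grassmannian contains all the solutions, so compactness does not stop a solution from escaping to infinity. We rule this out in Section~\ref{sec lift}, by proving a form of the Bohr-Sommerfeld rule. Integer labels of this kind are discussed for $d=2$ in~\cite{GT}.

We do not treat positive-dimensional problems, nor families far from the real locus, so Speyer's flatness theorem~\cite[Theorem 1.1]{Speyer} is not extended in full. The restriction to split curves cannot be dropped; see Section~\ref{sec example}.

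\section{Notation and background} \label{sec notation}

For a partition $\mu$, let $a(\mu)$ be the translate of $(\mu_d+1, \mu_{d-1}+2, \ldots, \mu_1+d)$ whose entries sum to zero. The entries of $a(\mu^C)$ are the negatives of those of $a(\mu)$. We write $p \mapsto \bar p$ for conjugation on any real curve.

Let $C$ be a smooth split curve. Uniformizing the interior of $\Sigma$ by the upper half plane, and reflecting in the real axis, gives the presentation $C = \hC/\Gamma$. The set $\hC$ contains $\CC \setminus \RR$, the preimage of $C(\RR)$ is $\hC \cap \RR\PP^1$, and $\hC \to C$ is the cover belonging to the kernel of $\pi_1(C) \to \pi_1(\Sigma)$. Let $C^{\circ}$ be the complement of the special points, and $\hC^{\circ}$ its preimage. The preimage in $C$ of an arc of $\Sigma$ is a loop, which we call its \newword{double}.

\begin{lemma} \label{lem loops}
Suppose that some disjoint arcs cut $\Sigma$ into discs. Then their doubles, together with small loops around the special points, normally generate the subgroup $\pi_1(\hC^{\circ})$ of $\pi_1(C^{\circ})$.
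\end{lemma}

\begin{proof}
The doubles cut $C$ into planar pieces. Killing all the listed loops therefore leaves the fundamental group of the dual graph, and this graph is a deformation retract of $\Sigma$.
\end{proof}

A \newword{real family} is a family of stable pointed curves $C_b$ over a complex manifold $B$, with compatible conjugations, whose fibers over $B(\RR)$ are split. The universal deformations of split curves are real families, and their real loci are the charts of $\Msp$. To prove that $\cS(\lambda_{\bullet})$ covers $\Msp$ means to prove that it covers $B(\RR)$ for each of these families.

We now recall opers~\cite{BD}. Let $Z = \sum z_i$, and let $\omega$ be the relative dualizing sheaf twisted by $Z$. It has positive degree on every component of every fiber. A local generator $\theta$ of $\omega^{-1}$ is a derivation. We can take $\theta = x \partial_x$ near a marked point, and $\theta = x \partial_x = -y \partial_y$ near a node $xy=t$. An \newword{oper} assigns to each $\theta$ an operator
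$$L = \theta^d + q_2 \theta^{d-2} + \cdots + q_d$$
with holomorphic coefficients, so that replacing $\theta$ by $u \theta$ replaces $L$ by $u^{(d+1)/2} L u^{(d-1)/2}$. Thus solutions of $Lf=0$ are differentials of weight $(1-d)/2$. Under this change, $q_k$ becomes $u^k q_k$ plus a combination of $1$, $q_2$, \dots, $q_{k-1}$.

The \newword{exponents} of $L$ at a special point $x=0$ are the roots of $s^d + \sum q_k(0) s^{d-k}$, for $\theta = x\partial_x$. An oper on a nodal curve is the same as an oper on each component, with opposite exponents at the two branches of each node.

Opers with exponents $a(\lambda_i)$ at $z_i$ form a torsor under a filtered vector bundle with graded pieces $\omega^k(-Z)$, for $2 \leq k \leq d$. On each fiber, $H^1(\omega^k(-Z))$ is dual to $H^0(\omega^{1-k})=0$. So the global opers with these exponents form an affine bundle $\Op \to B$. By Riemann-Roch, its rank is
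$$D = (d^2-1)(g-1) + r \binom{d}{2}.$$

Let $f = (f_1, \ldots, f_d)$ be a local basis of solutions of $L$. The \newword{Wronski matrix} $F$ has rows $f$, $\theta f$, \dots, $\theta^{d-1} f$. It satisfies $\theta F = AF$, where $A$ is the companion matrix of $L$. Its determinant is constant and independent of $\theta$, and we normalize it to be $1$. The entries $f_a^{\ast}$ of the last column of $F^{-1}$ are a basis of solutions of the adjoint equation. In particular they are linearly independent, and they also have weight $(1-d)/2$.

\begin{lemma} \label{lem dictionary}
For a split curve $C$, the set $\cS(C, \lambda_{\bullet})$ is in bijection with the set of opers on $C$ which have exponents $a(\lambda_i)$ at $z_i$ and have scalar monodromy on every $\hC_v^{\circ}$.
\end{lemma}

\begin{proof}
We work on one component. Where a solution $\phi$ is unramified, it has a local lift $f$ with Wronskian $1$, unique up to a $d$-th root of unity. The operator with kernel spanned by the $f_a$ is $\Gamma$-invariant and has scalar monodromy on $\hC_v^{\circ}$. At a point $x=0$ of ramification $\mu$, we can take $f_j$ to be $x^{a_j(\mu)}$ times a unit. Cramer's rule then shows that the $q_k$ are holomorphic, and the exponents are $a(\mu)$.

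Conversely, an oper with scalar monodromy gives an unramified equivariant map $[f] : \hC_v^{\circ} \to \PP^{d-1}$. At a special point the singularity is regular, so the $f_a$ are meromorphic up to a common power of $x$. Hence the map extends, and the exponents are $a(\mu)$, where $\mu$ is its ramification. Finally, opposite exponents at a node correspond to complementary partitions.
\end{proof}

\section{The family $\cS(\lambda_{\bullet})$} \label{sec family}

Fix a real family, and abbreviate $\cS(\lambda_{\bullet})$ to $\cS$. By Lemma~\ref{lem dictionary}, $\cS$ is a subset of $\Op$ lying over $B(\RR)$, and we give it the subspace topology. In this section we show that it is locally cut out by $D$ holomorphic equations.

Fix $0 \in B(\RR)$. On each component $C_v$ of $C_0$, of genus $g_v$, choose the doubles of $g_v$ arcs which cut its quotient surface into one disc. Choose also a small conjugation invariant circle around each special point. We call all of these the \newword{test loops}. They persist in nearby fibers. For real $b$, they are doubles of arcs which cut the quotient surfaces of the components of $C_b$ into discs. So, by Lemma~\ref{lem loops}, an element of $\Op$ over $b$ lies in $\cS$ if and only if it has scalar monodromy on the test loops. In particular, \emph{$\cS$ is closed in $\Op$}.

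Fix $L_0 \in \cS$ over $0$, and let $(R, \fm)$ be the ring of germs of holomorphic functions on $\Op$ at $L_0$. A node has two test loops, but it imposes only $d^2-1$ conditions.

\begin{lemma} \label{lem normal}
Consider a node of $C_0$, with local equation $xy=t$, where $t \in \fm$. Let $a = \diag(a_1<\cdots<a_d)$ be the exponents of $L_0$ on the $x$-branch. There are a traceless matrix $c$ with entries in $\fm$, and an invertible holomorphic matrix $G$ near the node, such that
$$G x^a x^{c'} \quad \mbox{and} \quad G y^{-a} y^{-c''}$$
solve $\theta F = AF$ on $x \neq 0$ and on $y \neq 0$ respectively. Here
$$c'_{ij} = t^{\max(a_j-a_i,0)} c_{ij}, \qquad c''_{ij} = t^{\max(a_i-a_j,0)} c_{ij}.$$
At a marked point there is likewise a solution $G x^a x^c$, with $c$ strictly lower triangular and with entries in $\fm$.
\end{lemma}

\begin{proof}
Put $x_m = x^m$ for $m \geq 0$ and $x_m = y^{-m}$ for $m \leq 0$, so that $\theta x_m = m x_m$. A function near the node has a unique expansion $\sum h_m x_m$ with $h_m \in R$. Fix $\epsilon>0$ and a neighborhood $U$ of $L_0$ on which $|t| < \epsilon^2$. The series for which $\sum \epsilon^{|m|} \sup_U |h_m|$ is finite form a Banach algebra. After a constant change of frame we have $A = a+P$, and $P$ has arbitrarily small norm if $\epsilon$ and $U$ are small.

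The operator $\theta - [a, \ \cdot \ ]$ multiplies the $x_m$ term of the $(i,j)$ entry by the integer $m - a_i+a_j$. Call the term resonant if this integer is zero. Any matrix $X$ is uniquely of the form $\theta E - [a,E] + N$, with $N$ resonant and $E$ free of resonant terms, and $E$ and $N$ depend boundedly on $X$. By the contraction principle, the equation $X = P + PE - EN$ has a small solution. With $G = 1+E$, this equation reads
$$\theta G + G(a+N) = AG.$$
Write $N_{ij} = c_{ij} x_{a_i-a_j}$. Then $N = x^a c' x^{-a} = y^{-a} c'' y^a$, which gives the two stated solutions.

We have $\theta \log \det G = - \tr c$, and the image of $\theta$ has no $x_0$ term, so $\tr c=0$. At $L_0$, the matrices $c'$ and $c''$ are triangular and traceless with small diagonal entries, and $e^{2 \pi i c'}$ and $e^{2 \pi i c''}$ are scalar. So both vanish at $L_0$, and $c$ has entries in $\fm$.

At a marked point we use only the terms with $m \geq 0$, so $c$ is lower triangular. The exponents are $a_i+c_{ii}$. They are fixed, so $c_{ii}=0$.
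\end{proof}

Near $L_0$, the monodromy on the test loops at a node or marked point is scalar exactly when $c=0$. On each of the remaining $\sum g_v$ test loops, write the projective monodromy as $e^{2 \pi i c}$, with $c$ traceless and with entries in $\fm$. Let $I \subset R$ be the ideal generated by the entries of all the matrices $c$. Near $L_0$, the set $\cS$ is the part of the zero locus of $I$ which lies over $B(\RR)$. The next lemma lets us discard some of the generators.

\begin{lemma} \label{lem rigid}
Let $V$ be the space of solutions of $L_0$ at a base point of $C_v^{\circ}$. Suppose that $Y \in \mathrm{End}(V)$ commutes with the monodromy, and preserves the filtration by order of vanishing at each special point. Then $Y$ is scalar.
\end{lemma}

\begin{proof}
The matrix $FYF^{-1}$ is single valued on $C_v^{\circ}$. At a special point, in a basis with $F = Gx^a$, the matrix $Y$ is lower triangular, so $FYF^{-1}$ is holomorphic. Its first row defines a global differential operator of order less than $d$ which acts on solutions as $Y$. If this operator has order $k$, its leading coefficient is a nonzero section of $\omega^{-k}$ on $C_v$. Hence $k=0$, and the coefficient is constant.
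\end{proof}

\begin{prop} \label{prop equations}
The ideal $I$ can be generated by $D$ elements.
\end{prop}

\begin{proof}
Let $C_0$ have $e$ nodes and $s$ components, so that $g = \sum g_v + e - s+1$. Let $\mathcal{E}$ be the vector space of tuples consisting of a traceless matrix for each node and for each of the $\sum g_v$ loops, and a strictly lower triangular matrix for each marked point. Then $\dim \mathcal{E} = D + s(d^2-1)$, and our generators form an element $\mathbf{c}$ of $\mathcal{E} \otimes I$.

Cut $C_v$ along its test loops and discard the small discs. What remains is planar, so the product of the projective monodromies around its boundary circles is $1$. Each factor is conjugate over $R$ to $e^{\pm 2 \pi i c}$, $e^{\pm 2 \pi i c'}$ or $e^{\pm 2 \pi i c''}$. Modulo $\fm I$, the product becomes a sum, and we may evaluate $t$ and the conjugating matrices at $L_0$. We obtain a linear map
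$$\ell : \mathcal{E} \to \bigoplus_v \mathfrak{sl}(V_v) \quad \mbox{with} \quad \ell(\mathbf{c}) \equiv 0 \bmod \fm I,$$
where $V_v$ is the solution space on $C_v$.

We claim that $\ell$ is onto. When $t=0$, the strictly lower triangular part of $c$ enters only $c'$, and the strictly upper triangular part enters only $c''$. So, for each special point of $C_v$, the image of $\ell$ contains all endomorphisms of $V_v$ which raise the order of vanishing at that point. Each of the $g_v$ other loops appears twice in the boundary, with opposite orientations. It contributes all elements $X - \rho X \rho^{-1}$, where $\rho$ is the monodromy of the corresponding generator of the Schottky group. An element of $\mathfrak{sl}(V_v)$ orthogonal to all of these under the trace form satisfies the hypotheses of Lemma~\ref{lem rigid}, and so is zero. This proves the claim.

Thus $\mathbf{c}$ lies in $\ker \ell \otimes I$ modulo $\fm I$, and $\dim I/\fm I \leq \dim \ker \ell = D$. Nakayama's lemma finishes the proof.
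\end{proof}

\section{Reality and transversality} \label{sec real}

Let $C$ be one component of a split curve, and let $L$ be the oper of a solution on it. We always choose $\theta$ to be invariant under conjugation. The conjugate oper $\bar L$ has coefficients $\overline{q_k(\bar p)}$ and Wronski matrix $\widetilde F(p) = \overline{F(\bar p)}$. It has the same exponents as $L$.

On $\hC^{\circ}$, the monodromy of $F$ is a character with values in the $d$-th roots of unity. Conjugation acts on $H_1(\hC^{\circ})$ by $-1$, since the complement of $\hC^{\circ}$ lies in $\RR\PP^1$. So $\widetilde F$ has the same character.

Let $\delta$ be the difference of two opers on $C$ with the same exponents. We also write $\delta$ for its row vector of coefficients, which vanishes at the special points. Let $\mathbf{e}$ be the last standard basis vector, and $\theta^{\vee}$ the one-form dual to $\theta$. Then
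$$\eta = \widetilde F^{-1} \, \mathbf{e} \, \delta \, F \ \theta^{\vee}$$
is a single valued matrix of holomorphic one-forms on $\hC^{\circ}$. It does not depend on $\theta$, since its entries are products of differentials of weights $(1-d)/2$ and $(1+d)/2$.

\begin{lemma} \label{lem positive}
If $\eta$ is exact on $\hC^{\circ}$, then $\delta=0$.
\end{lemma}

\begin{proof}
Put $k(w,z) = \delta(w) F(w) F(z)^{-1} \mathbf{e} = \sum_a (\delta f_a)(w) f_a^{\ast}(z)$. Since $\mathbf{e}\,\delta$ has rank at most one,
\begin{equation} \label{eq square}
\tr \left( \eta(w) \overline{\eta(z)} \right) = k(w, \bar z) \, \overline{k(z, \bar w)} \ \theta^{\vee}(w) \overline{\theta^{\vee}(z)}.
\end{equation}
Define $J(z) = \int_{\bar z}^z \eta$ and $\alpha = \tr (J \bar \eta)$. The form $dJ - \eta$ has type $(0,1)$, so
$$d \alpha = \tr (\eta \wedge \bar \eta) = |k(z, \bar z)|^2 \ \theta^{\vee} \wedge \overline{\theta^{\vee}}.$$
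An element of $\Gamma$ sends $F$ to $F \rho$ for some constant $\rho$. It commutes with conjugation, so it acts on both $\eta$ and $J$ by $X \mapsto u \bar \rho^{-1} X \rho$, for a scalar $u$ with $|u|=1$. Hence $\alpha$ descends to $C^{\circ}$.

Take a real coordinate $x$ at a special point, and $\theta = x \partial_x$. There $F = G x^a$ up to a constant matrix on the right, so $F(w) F(z)^{-1}$ is bounded for $|w|=|z|=\epsilon$. Hence $k = O(\epsilon)$ on this circle. Computing $J$ along the circle and using~\eqref{eq square}, we see that the integral of $\alpha$ around it is $O(\epsilon^2)$.

Stokes' theorem on $C^{\circ}$ now gives $k(z, \bar z) = 0$ for all $z$. As $k$ is holomorphic, it vanishes identically. The $f_a^{\ast}$ are independent, so $\delta f_a=0$ for every $a$. Since $\delta$ has order less than $d$, it is zero.
\end{proof}

\begin{prop} \label{prop etale}
Every point $L_0$ of $\cS$ is real and reduced. Near $L_0$, the zero locus of $I$ is the graph of a holomorphic section of $\Op \to B$. In particular, $\cS \to B(\RR)$ is a local homeomorphism.
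\end{prop}

\begin{proof}
On each component, take $\delta = \bar L_0 - L_0$. Then $\mathbf{e}\,\delta$ is the difference of the two companion matrices, so $\eta = d(\widetilde F^{-1} F)$. The matrix $\widetilde F^{-1} F$ is single valued, and Lemma~\ref{lem positive} gives $L_0 = \bar L_0$. A basis of solutions which is real on a real interval now gives a real representative of $\phi$.

Next, let $L_0 + \epsilon \delta$, with $\epsilon^2=0$, be an oper on $C_0$ at which $I$ vanishes. Its exponents at a node are $a_i+c_{ii} = a_i$, so $\delta$ vanishes at every special point. Its projective monodromy on $\hC_v^{\circ}$ is trivial. By variation of constants, the derivative of the monodromy along a loop is the integral of the traceless form $-F^{-1} \mathbf{e}\,\delta F \, \theta^{\vee}$, so this form is exact. Since $L_0$ is real, $\widetilde F$ is $F$ times a constant matrix. So $\eta$ is exact and $\delta=0$.

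Thus the $D$ generators of Proposition~\ref{prop equations} have independent differentials along the $D$-dimensional fiber of $\Op$, and the implicit function theorem applies.
\end{proof}

\section{Lifting paths} \label{sec lift}

To pass from a local homeomorphism to a cover, we must show that a solution cannot go to infinity in $\Op$ while the curve converges. For the oper of a solution, define
$$T(p) = F(p) F(\bar p)^{-1}$$
on each $\hC_v^{\circ}$. This matrix has determinant $1$. It is well defined up to a $d$-th root of unity and, with the same ambiguity, it descends to $C_v^{\circ}$. We will bound $T$, and then use it to show that a large solution has nearly integral periods.

\subsection{A bound independent of the solution}

For $d=2$, the next result is the Schwarz lemma. The proof is Ahlfors' maximum principle argument, applied to the Toda equations satisfied by the osculating flag of $\phi$.

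\begin{prop} \label{prop bound}
Let $z$ be the coordinate on $\hC_v \subseteq \PP^1$, and take $\theta = \partial_z$. Then the upper right entry of $T$ satisfies $|T_{1d}(z)| \leq |z - \bar z|^{d-1}$.
\end{prop}

\begin{proof}
For $0 \leq k \leq d$ and nonreal $z$, put
$$W_k = \det \left( f(z), \ldots, f^{(k-1)}(z), f(\bar z), \ldots, f^{(d-k-1)}(\bar z) \right), \quad u_k = \frac{|W_k|}{|z-\bar z|^{k(d-k)}}.$$
Then $u_0=u_d=1$ and $|T_{1d}| = |W_1|$. The determinant $W_k$ has weight $-k(d-k)/2$ in each of $z$ and $\bar z$. So $u_k$ is unaffected by real M\"obius changes of coordinate, and it is $\Gamma$-invariant.

We first show that $u_k$ is bounded. As $C_v$ is compact, it is enough to work near a real point of $\hC_v$, say $0$. Let $(p_1, \ldots, p_d)$ be a holomorphic lift of $\phi$ with vanishing orders $e_1<\cdots<e_d$. Its Wronskian $w$ vanishes to order exactly $m = \sum e_j - \binom{d}{2}$. The holomorphic function
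$$\tau(x_1, \ldots, x_d) = \det (p_i(x_j)) \Big/ \prod_{i<j} (x_j-x_i)$$
vanishes to order at least $m$ at the origin. Up to a constant factor, $u_k$ is $|\tau(z, \ldots, z, \bar z, \ldots, \bar z)|$ divided by $|w(z)|^{k/d} |w(\bar z)|^{1-k/d}$. So it is bounded. Let $m_k = \sup u_k$.

The three term Pl\"ucker relation gives
$$W_k \, \partial \bar \partial W_k - \partial W_k \, \bar \partial W_k = \pm W_{k-1} W_{k+1} \qquad (0<k<d).$$
Write $y = |\Imag z|$. Wherever $u_k \neq 0$, it follows that
$$4y^2 \, \partial \bar \partial \log u_k \geq k(d-k) - u_{k-1} u_{k+1}/u_k^2.$$
On each half plane, the function $\psi = \log \left( (1+|z|^2+2y)/y \right)$ tends to $+\infty$ at the boundary and satisfies $4y^2 \partial \bar \partial \psi = 1$. If $m_k>0$, let $z_{\epsilon}$ maximize $\log u_k - \epsilon \psi$. Then $u_k(z_{\epsilon}) \to m_k$ as $\epsilon \to 0$, and
$$\epsilon \geq 1 - m_{k-1} m_{k+1}/u_k(z_{\epsilon})^2.$$
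So $m_k^2 \leq m_{k-1} m_{k+1}$ for $0<k<d$. If the largest $m_k$ exceeded $1$, this would fail at the first index where it is attained. Hence $m_1 \leq 1$.
\end{proof}

\subsection{Periods of large solutions}

Fix $0 \in B(\RR)$, and shrink $B$ as needed. Choose a real meromorphic function $\zeta$ on the family, nonconstant on each component of $C_0$; a ratio of two general real sections of $\omega^3$ will do. Let $X \subset C_0$ be the complement of the special points, the zeros of the denominator and the critical points of $\zeta$. For $b$ near $0$, a relatively compact open subset of $X$ has a unique embedding in $C_b$ which is close to the inclusion and preserves $\zeta$. For real $b$, these embeddings commute with conjugation. We use them to regard opers on $C_b$ as operators on compact parts of $X$.

Let $H = \bigoplus_{k=2}^d H^0(C_0, \omega^k(-Z))$, with the scaling action $\hbar \cdot (h_k) = (\hbar^k h_k)$. By choosing a section of $\Op$ and splitting its filtration, identify $\Op$ with $B \times H$. We arrange that $h_k$ affects only $q_k$, \dots, $q_d$, and that, for $b=0$ and $\theta = \partial_{\zeta}$, it contributes $h_k/d\zeta^k$ to $q_k$.

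For $\hbar>0$ and $Q \in H$, the triple $(b, \hbar, Q)$ will stand for the oper $(b, \hbar^{-1} \cdot Q)$. The triple is \newword{admissible} if this oper lies in $\cS$. From now on we take $\theta = \hbar \partial_{\zeta}$, which multiplies $q_k$ by $\hbar^k$. The companion matrix $A$ is then holomorphic in $(b,\hbar,Q)$, even at $\hbar=0$. At $(0,0,Q)$, its characteristic polynomial is
$$\xi^d + \sum_k (Q_k/d \zeta^k) \, \xi^{d-k}.$$
We call the zeros of this polynomial the \newword{roots} of $Q$. The forms $\xi \, d\zeta$ extend to a multivalued section of $\omega$ on each component of $C_0$. Admissible opers are real, so they satisfy
\begin{equation} \label{eq T}
\hbar \, dT = A T \, d\zeta - T \bar A \, d \bar \zeta.
\end{equation}

\begin{lemma} \label{lem poly}
For admissible triples with $Q$ bounded and with $b$ and $\hbar$ small, $T$ and $T^{-1}$ are $O(\hbar^{1-d})$, uniformly on any compact subset of $X$.
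\end{lemma}

\begin{proof}
Every point of $X$ lies in a conjugation invariant disc which is relatively compact in $X$: join the point to the real locus by an arc and thicken the double of that arc. Identify such a disc with the unit disc, respecting conjugation. It lifts to a real univalent map $\sigma$ into the Schottky cover of a component of $C_b$. This map omits a real point, namely a special point or a limit point of $\Gamma$. So, after a real M\"obius transformation, $\sigma$ is holomorphic with $\sigma(0)=0$ and $\sigma'(0)=1$. In the coordinate of the disc, Proposition~\ref{prop bound} says that $|T_{1d}| \leq |2 \Imag \sigma / \sigma'|^{d-1}$. By the Koebe distortion theorem, this is bounded on compact sets, independently of $\sigma$. Passing to $\theta = \hbar \partial_{\zeta}$, we get $T_{1d} = O(\hbar^{1-d})$.

We claim that $|T(p)|$ is at most a constant times the supremum of $|T_{1d}|$ on the $\zeta$-disc of radius $\hbar$ about $p$. If not, rescale these discs to radius $1$, normalize $|T(p)|=1$, and pass to a limit by Montel's theorem. We obtain a companion matrix and a nonzero solution $T = F M \bar F^{-1}$ of~\eqref{eq T}, with $\hbar=1$ and $M$ constant, such that $\sum f_a M_{ab} \overline{f_b^{\ast}}$ vanishes identically. The $f_a$ are independent, as are the $f_b^{\ast}$, so $M=0$, a contradiction.

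This bounds $T$. To bound its inverse, use $T(p)^{-1} = T(\bar p)$.
\end{proof}

Fix $Q^0 \in H$. After removing a suitable finite set from $X$, the distinct roots of $Q^0$ form an unbranched cover $S^{\circ}$, on which their multiplicities are locally constant. Let $\gamma$ be a loop in $S^{\circ}$, along which the root $\xi$ has multiplicity $m$. For $(b, \hbar, Q)$ near $(0,0,Q^0)$, exactly $m$ eigenvalues of $A$ are near $\xi$ along $\gamma$. Let $\Xi$ be their sum, and define the continuous function
$$P_{\gamma}(b, \hbar, Q) = \oint_{\gamma} \Xi \, d \zeta.$$

\begin{lemma} \label{lem periods}
\mbox{}
\begin{enumerate}
\item There is a neighborhood of $(0,0,Q^0)$ in which, along any path of admissible triples with $\hbar$ fixed, $\Imag P_{\gamma}$ varies by $O(\hbar)$. The implied constant does not depend on the path.
\item If $(0,0,Q^0)$ is a limit of admissible triples, then the roots of $Q^0$ at real points of $X$ are real.
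\end{enumerate}
\end{lemma}

\begin{proof}
If $m=d$, then $\xi = \Xi=0$ and there is nothing to prove for this root. So assume that $m<d$. We begin with the classical reduction to block form~\cite{Wasow}. We claim that there is a holomorphic matrix $G$ on a neighborhood of $\gamma$, continuous in $(b,\hbar,Q)$, with $G$ and $G^{-1}$ bounded, such that
$$G^{-1} A G - \hbar G^{-1} \partial_{\zeta} G = \begin{pmatrix} A_1 & 0 \\ 0 & A_2 \end{pmatrix} + O(\hbar^{2d}), \qquad \tr A_1 = \Xi + O(\hbar).$$
Holomorphic vector bundles on an open Riemann surface are trivial. So, at $(0,0,Q^0)$, we can choose frames for the generalized $\xi$-eigenspace of $A$ and for the sum of the other generalized eigenspaces. Applying the spectral projections of $A$ to these frames gives a $G$ for which the off-diagonal part is $O(\hbar)$. Suppose that the off-diagonal part $N$ is $O(\hbar^j)$. The diagonal blocks have disjoint spectra, so there is a unique off-diagonal $E$ with $[\diag(A_1,A_2), E] = -N$, and it is $O(\hbar^j)$. Replacing $G$ by $G(1+E)$ makes the off-diagonal part $O(\hbar^{j+1})$ on a slightly smaller neighborhood. Finitely many steps prove the claim.

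For an admissible triple, write $U = G^{-1} T \bar G$ in blocks $U_{ij}$. By~\eqref{eq T} and Lemma~\ref{lem poly},
\begin{equation} \label{eq blocks}
\hbar \, dU_{ij} = A_i U_{ij} \, d\zeta - U_{ij} \bar A_j \, d \bar \zeta + O(\hbar^{d+1}).
\end{equation}

We use a standard estimate. Let $M_0$ be a matrix with no eigenvalue on the imaginary axis. There are $\kappa$, $\kappa'>0$ such that, if $\hbar \dot v = M(s) v + e(s)$ on $[-l, l]$ with $M(s)$ sufficiently close to $M_0$, then
$$|v(0)| \leq \kappa' \left( e^{-\kappa l/\hbar} \sup |v| + \sup |e| \right).$$
To see this, treat $(M-M_0)v$ as part of the forcing term. Integrate the stable part of $v$ forward from $-l$ and the unstable part backward from $l$. The contribution of $(M-M_0)v$ is then absorbed in the norm $\sup e^{-\kappa |s|/\hbar} |v(s)|$.

Fix a point of $\gamma$, and restrict~\eqref{eq blocks} for $U_{12}$ to short segments in a direction $w \in \CC$. At $(0,0,Q^0)$, the operator on the right has eigenvalues $w \xi - \overline{w \xi'}$, where $\xi'$ runs over the other roots. Their real parts are $\Real (w (\xi - \xi'))$, which are nonzero for general $w$. So the estimate applies near this point. By compactness of $\gamma$ and Lemma~\ref{lem poly}, we get $U_{12} = O(\hbar^{d+1})$ along $\gamma$. The same holds for $U_{21}$.

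Since $U^{-1} = O(\hbar^{1-d})$, it follows that $U_{11}$ is invertible, with inverse $O(\hbar^{1-d})$. Now~\eqref{eq blocks} gives
$$d \log \det U_{11} = 2i \hbar^{-1} \Imag ( \tr A_1 \, d \zeta) + O(\hbar).$$
On going around $\gamma$, the matrix $U$ is multiplied by a $d$-th root of unity. Therefore
$$\hbar^{-1} \Imag \oint_{\gamma} \tr A_1 \, d \zeta \ \in \ \frac{\pi}{d} \ZZ + O(\hbar).$$
The left side is continuous along a path of triples, so for small $\hbar$ it stays near one element of $\frac{\pi}{d} \ZZ$. It differs from $\hbar^{-1} \Imag P_{\gamma}$ by $O(1)$. This proves~(1).

For~(2), let $\gamma$ be a constant loop over a real point $p$. Then $T(p)$ is a root of unity, so the off-diagonal blocks of $G^{-1} \bar G$ tend to zero. In the limit, the generalized $\xi$-eigenspace of the real matrix $A(p)$ is invariant under conjugation. So $\xi$ is real. The finitely many omitted points follow by continuity.
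\end{proof}

\subsection{Solutions do not escape}

The roots of $Q$ may be highly degenerate, and may change type as $Q$ moves. We handle this by passing to a subvariety of $H$ on which they are equisingular.

\begin{prop} \label{prop escape}
Let $L_s = (b(s), h(s))$, for $0 \leq s<1$, be a path in $\cS$ such that $b(s) \to 0$ as $s \to 1$. Then $h(s)$ does not tend to infinity.
\end{prop}

\begin{proof}
Put $|h| = \max \|h_k\|^{1/k}$, and suppose that $|h(s)| \to \infty$. For each large integer $n$, choose an interval on which $|h(s)|$ goes from $n$ to $2n$ without exceeding $2n$. These intervals tend to $1$. Taking $\hbar=1/n$ and $Q = \hbar \cdot h(s)$, we obtain paths of admissible triples. Their $Q$-coordinates form paths $\pi_n$ in a fixed compact subset of $H$, running from $|Q|=1$ to $|Q|=2$.

Call $K \subset H$ a \newword{trace} if it has more than one point and is a Hausdorff limit of subpaths of the $\pi_n$, along a sequence $n \to \infty$. Traces exist, and they are compact and connected. If $Q^0$ lies in a trace $K$, then $K$ contains traces through $Q^0$ of arbitrarily small diameter. Indeed, start the subpaths at points tending to $Q^0$, stop them on first reaching a small sphere about $Q^0$, and pass to a subsequence.

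Choose a trace $K$ whose Zariski closure $\cZ$ in the complex vector space $H$ is minimal. Then every trace inside $K$ is Zariski dense in $\cZ$. Some point of $K$ lies on only one irreducible component of $\cZ$, and small traces through it lie in that component. So $\cZ$ is irreducible.

Let $C'$ be the normalization of $C_0$. The roots $\xi \, d\zeta$ of the points of $\cZ$ form a reduced variety, finite over $\cZ \times C'$. By generic smoothness, there are a smooth dense Zariski open $\cZ^{\circ} \subseteq \cZ$, and a closed subvariety $\cB \subset \cZ^{\circ} \times C'$, finite and \'etale over $\cZ^{\circ}$, such that the distinct roots form an unbranched cover of the complement of $\cB$. Their multiplicities are locally constant there. We include $\cZ^{\circ} \times (C' \setminus X)$ in $\cB$.

Pick $Q^0 \in K \cap \cZ^{\circ}$. Let $S^{\circ}$ be the part of this cover over $Q^0$, and let $S$ be its smooth compactification. Choose finitely many loops generating $H_1(S^{\circ})$, and a small loop around each puncture. For $Q \in \cZ^{\circ}$ near $Q^0$, let $\Psi(Q)$ list the imaginary parts of the periods of $\xi \, d\zeta$ on the generating loops, and the real parts of its periods on the small loops.

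We need the shape of the roots at a puncture. Let $x$ be a local coordinate on $C'$ in which $\cB$ is $x = \beta(Q)$, let $e$ be the ramification index, and put $w = (x - \beta(Q))^{1/e}$. Then
\begin{equation} \label{eq puiseux}
\xi \, d\zeta = \varphi(w,Q) \, dx \qquad \mbox{or} \qquad \xi \, d \zeta = \varphi(w,Q) \, dx/x,
\end{equation}
with $\varphi$ bounded and hence holomorphic. The second case occurs at special points, where we take $x$ real and $\beta=0$. The period on the small loop is $0$ in the first case and $2 \pi i e \, \varphi(0,Q)$ in the second. For $Q \in K$, the roots at real $x$ are real by Lemma~\ref{lem periods}(2), so $\varphi(0,Q)$ is real in the second case. Together with Lemma~\ref{lem periods}(1), this shows that $\Psi$ is constant on every sufficiently small trace through $Q^0$ contained in $K$.

On the other hand, we claim that $\Psi$ is an immersion at $Q^0$. Let $\dot Q$ be a tangent vector to $\cZ^{\circ}$, and let $\dot \xi \, d \zeta$ be the derivative of the root at a fixed point of $C'$. In the first case of~\eqref{eq puiseux}, it equals
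$$\left( e w^{e-1} \dot \varphi - \dot \beta \, \partial_w \varphi \right) dw,$$
which is holomorphic. In the second case, it has at most a simple pole. Suppose that $d \Psi (\dot Q)=0$. Then all periods of $\dot \xi \, d\zeta$ are real, and those around punctures are also purely imaginary. So it has no residues, and is a holomorphic form with real periods on the compact surface $S$. Such a form is zero. The multiplicities of the roots are constant, so $\dot Q=0$, proving the claim.

Thus $\Psi$ is injective near $Q^0$. This is a contradiction, since a trace has more than one point.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm cover}]
Reality and reducedness were shown in Proposition~\ref{prop etale}. A local homeomorphism from a Hausdorff space to a manifold is a cover if all paths lift. So let $b : [0,1] \to B(\RR)$ be a path, lifted to $L_s$ for $s<1$. By Proposition~\ref{prop escape}, the $L_s$ have a limit point $L_1$ in $\Op$ as $s \to 1$. It lies in $\cS$, as $\cS$ is closed. Near $L_1$, the set $\cS$ is the graph of a continuous section. Our lift agrees with this section at some times arbitrarily close to $1$. By uniqueness of lifts, it agrees at all times close to $1$, and so it extends to $s=1$.

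Finally, let $g=0$ and $\sum |\lambda_i| = d(n-d)$. A point of Speyer's cover gives a $d$-dimensional space of binary forms on each component, and hence a point of~\eqref{eq fiber}. This map is continuous. Indeed, convergence in $\Op$ can be tested away from the special points, where the coefficients of the oper are linear forms in the Pl\"ucker coordinates divided by the nonvanishing Wronskian. Over a smooth curve the map is bijective: from $\phi$ we recover the space of forms by restoring the base points prescribed by the $\lambda_i$, and the Pl\"ucker formula shows that the degree is $n-1$. A map of covers of the connected space $\Mbar{r}(\RR)$ which is bijective on one fiber is an isomorphism.
\end{proof}

\section{Growth diagrams on surfaces} \label{sec growth}

We first review the spaces which replace the associahedra of genus zero. See~\cite{SS} for Teichm\"uller spaces of real curves, and~\cite{HK} for the comparison with deformations of stable curves.

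Fix $\Sigma$. Consider split curves together with a map from $\Sigma$ to their quotient by conjugation, which respects the marked points, contracts some arcs of some triangulation to the nodes, and is otherwise a homeomorphism. Let $\overline{\cT}(\Sigma)$ be the space of these, up to isotopy. The smooth curves form the Teichm\"uller space $\cT(\Sigma)$.

A triangulation $\Delta$ has $3g-3+r$ arcs, whose doubles form a pants decomposition. Consider the open subset of $\overline{\cT}(\Sigma)$ where only arcs of $\Delta$ are contracted. The hyperbolic lengths of the doubles identify it with $[0,\infty)^{3g-3+r}$, and identify $\cT(\Sigma)$ with $(0,\infty)^{3g-3+r}$. Thus $\overline{\cT}(\Sigma)$ is a manifold with corners whose interior is a cell, and so it is contractible. It carries a continuous family of split curves, which maps it to $\Msp$. We write $C_{\Delta}$ for the corner where all the arcs of $\Delta$ are contracted. The components of $C_{\Delta}$ are three-pointed lines, one for each triangle.

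We also use the fact that any two triangulations are connected by flips~\cite{Hatcher}. To pass to the language of that paper, collapse each component of $\partial \Sigma \setminus \{z_1, \ldots, z_r\}$ to a vertex, and open each $z_i$ into a boundary edge.

\begin{proof}[Proof of Theorem~\ref{thm growth}]
By Theorem~\ref{thm cover}, the pullback of $\cS$ to $\overline{\cT}(\Sigma)$ is a cover of a contractible space, so it is trivial. By~\eqref{eq fiber}, its fiber over $C_{\Delta}$ is the set of labelings of $\Delta$. So a sheet gives a labeling of every triangulation and, for each fixed $\Delta$, this is a bijection from sheets to labelings of $\Delta$.

Let $\Delta$ and $\Delta'$ differ by a flip. The locus where their common arcs are contracted is an interval joining $C_{\Delta}$ to $C_{\Delta'}$. Along it, one piece of the curve runs through an edge of $\Mbar{4}(\RR)$, and the other components are fixed three-pointed lines. Follow a sheet along this interval. The exponents at the persistent nodes vary continuously in a discrete set, so the partitions there are constant. The solutions on the three-pointed lines then lie in fixed finite sets, so they are constant too. The solution on the four-pointed piece moves continuously in Speyer's cover, so its values at the two ends are related by shuffling. Hence each sheet gives a growth diagram.

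Since triangulations are connected by flips, a growth diagram is determined by its labeling of $\Delta$. Every labeling of $\Delta$ comes from exactly one sheet, so every growth diagram does too.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor count}]
The first claim is Theorem~\ref{thm growth} at one point of $\cT(\Sigma)$. Put $M = \bigotimes V_{\lambda_i}$. Apply the Peter-Weyl theorem to each edge of the dual graph of the triangulation, and contract a spanning tree. This shows that the number of labelings is the dimension of
$$\left( \CC[\SL_d^g] \otimes M \right)^{\SL_d},$$
where $\SL_d$ acts on $\SL_d^g$ by conjugation. If $d$ does not divide $\sum |\lambda_i|$, the action of the center shows that this space is zero. Otherwise, the zero weight space $M_0$ is nonzero. For $g \geq 1$, our space contains $\bigoplus_{\nu} (V_{\nu}^{\ast} \otimes V_{\nu} \otimes M)^{\SL_d}$. The summand indexed by $\nu$ has dimension $\dim M_0$ whenever the parts of $\nu$ are far enough apart, so the sum is infinite dimensional.
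\end{proof}

\subsection{Crossing a wall}

A curve with one node lies on a wall of $\Msp$. Locally the wall is $t=0$, where $xy=t$ is the equation of the node in real coordinates. The map $y = t/x$ sends $\Imag x>0$ to $\Imag y<0$ or to $\Imag y>0$, according to the sign of $t$. So, if the surface on one side is $\Sigma$ and the wall contracts the arc $\alpha$, then the surface $\Sigma'$ on the other side is obtained by cutting along $\alpha$ and regluing with a half twist. A triangulation $\Delta$ of $\Sigma$ containing $\alpha$ gives a triangulation $\Delta'$ of $\Sigma'$ with the same arcs and triangles.

\begin{prop} \label{prop wall}
Fix such a $\Delta$. A sheet over $\cT(\Sigma)$ continues across the wall to a given sheet over $\cT(\Sigma')$ if and only if their growth diagrams give the same labeling to $\Delta$ and $\Delta'$.
\end{prop}

\begin{proof}
Contracting $\alpha$ identifies a connected face of $\overline{\cT}(\Sigma)$ with a face of $\overline{\cT}(\Sigma')$, and takes $C_{\Delta}$ to $C_{\Delta'}$. Two sheets continue each other when they agree on this face. Two sections of a cover over a connected space agree if and only if they agree at one point, and we use the point $C_{\Delta}$.
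\end{proof}

The rest of the new growth diagram is found by shuffling. When $\Sigma$ is a disc, the half twist reverses the marked points on one side of a chord, as in~\cite[Section 6.1]{Speyer}. In higher genus, it can change the number of real circles of the curve and the orientability of $\Sigma$.

\subsection{Examples in genus one} \label{sec example}

Let $d=2$ and $g=r=1$. The curves $\CC^{\ast}/q^{\ZZ}$, for $-1<q<1$, are split. The surface $\Sigma$ is an annulus for $q>0$ and a M\"obius band for $q<0$, and the nodal curve $q=0$ is the wall between them. There is one arc and one triangle. For $\lambda_1 = (2l)$, the set $\LR((2l), (k), (k))$ has one element if $k \geq l$ and is empty otherwise. The opers are the Lam\'e operators of index $l$, and the solutions are those with monodromy $\pm 1$ around a circle centered at $0$. So Corollary~\ref{cor count} gives one for each $k \geq l$, with exponents $\pm (k+1)/2$ at the node. This agrees with Ince's classical theorem that all spectral gaps of the Lam\'e operator after the first $l$ are closed.

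Finally, we show that the cover need not extend over a node with conjugate branches. Take $\lambda_1 = \emptyset$ and $C = \CC/(\ZZ + i s \ZZ)$, with coordinate $w$ and conjugation $w \mapsto \bar w$. The Schottky cover is $\CC/is\ZZ$, and the solutions are $e^{2 \pi k w/s}$ for $k \geq 1$. Put $x = e^{2 \pi i w}$ and $\theta = x \partial_x$. As $s \to \infty$, the curve tends to the $x$-line with the conjugate points $0$ and $\infty$ identified. The opers of the solutions are
$$\theta^2 + k^2/(4s^2),$$
and every one of them tends to $\theta^2$. So infinitely many sheets come together at a single point, and Theorem~\ref{thm cover} does not extend to all real stable curves.

\end{document}
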